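# Shared randomness does not increase the quantum capacity of an arbitrarily varying quantum channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ahlswede, Bjelaković, Boche and Nötzel conjectured that the deterministic and random-code entanglement transmission capacities of every arbitrarily varying quantum channel are equal. We prove this for arbitrary state sets and every error level below one, with or without state information at the encoder. When the capacity is positive, unlimited shared randomness can be replaced by $O(\log n)$ extra channel uses. We also determine how far the equality extends to jammers with quantum inputs. It persists if the jammer carries fewer than $Q/2$ qubits per channel use across the middle of the block, where $Q$ is the random-code capacity, and the constant $1/2$ is optimal.

## 1. Introduction

### 1.1 The model

Hilbert spaces are finite-dimensional and $\log$ is to base 2. Let $\Phi_L$ be the maximally entangled state on $\mathbb C^L\otimes\mathbb C^L$ and $\pi_L$ the maximally mixed state on $\mathbb C^L$. For a channel $\Lambda$ on $\mathbb C^L$, put $F(\Lambda)=\operatorname{tr}\Phi_L(\mathrm{id}\otimes\Lambda)(\Phi_L)$.

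An *arbitrarily varying quantum channel* (AVQC) is a family $\mathfrak I=\{\mathcal N_s\}_{s\in S}$ of channels from $A$ to $B$, where $S$ is any nonempty set. A jammer who knows the code chooses $s^n\in S^n$, and the channel is $\mathcal N_{s^n}=\mathcal N_{s_1}\otimes\dots\otimes\mathcal N_{s_n}$.

A *deterministic $(n,L)$ code* is a pair of channels $\mathcal E:\mathbb C^L\to A^n$ and $\mathcal D:B^n\to\mathbb C^L$. As in [3], these are arbitrary channels. Thus the sender Alice and the receiver Bob may use private randomness, but they share nothing. A *random code* is a probability distribution on such pairs, whose outcome the jammer does not know. The *error* of a code is
$$\sup_{s^n}\ \mathbb E\,\big[1-F(\mathcal D\circ\mathcal N_{s^n}\circ\mathcal E)\big].$$

Let $Q_{\rm det}(\mathfrak I,\lambda)$ and $Q_{\rm rand}(\mathfrak I,\lambda)$ be the suprema of $\liminf\frac1n\log L_n$ over sequences of codes of the respective kind whose errors have $\limsup$ at most $\lambda$. We omit $\lambda$ when it is $0$. The deterministic capacity for classical messages is $C_{\rm det}(\mathfrak I)$.

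This is the model with *no state information*. We also treat two other modes. With *noncausal* state information, $\mathcal E$ may depend on $s^n$. With *causal* state information, the encoder keeps a quantum memory and emits $A_i$ by an operation that depends only on $s_1,\dots,s_i$.

### 1.2 Previous results

Ahlswede, Bjelaković, Boche and Nötzel [3] proved, without state information, that
$$Q_{\rm rand}(\mathfrak I)=\lim_{n\to\infty}\frac1n\max_\rho\inf_{\mathcal N\in\operatorname{conv}\mathfrak I}I_c(\rho,\mathcal N^{\otimes n}),\tag{1}$$
where $I_c$ is the coherent information. They also proved a dichotomy: either $C_{\rm det}=0$ or $Q_{\rm det}=Q_{\rm rand}$. They conjectured that $Q_{\rm det}=Q_{\rm rand}$ always holds (see also [4, 5]).

For finite $S$, they showed that $C_{\rm det}=0$ exactly when $\mathfrak I$ is *$n$-symmetrizable* for every $n$. This means that for any finitely many states $\rho_i$ on $A^n$ there are distributions $q_i$ on $S^n$ such that $\sum_{s^n}q_j(s^n)\mathcal N_{s^n}(\rho_i)$ is symmetric in $i,j$. They proved $Q_{\rm rand}=0$ under the more restrictive hypothesis that the $q_i$ come from a letter-by-letter measurement of $\rho_i$.

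For finite $S$, Boche and Nötzel showed that any correlated i.i.d. source can replace perfect shared randomness [4]. They also showed that a bounded amount of shared randomness suffices for a fixed positive error, and that the analogue of the conjecture for classical messages is false [5].

Boche, Deppe, Nötzel and Winter [6] extended (1) and the dichotomy to jammers with quantum inputs. Cao, Yao and Berta [7] treat assisted classical capacities in that model. To our knowledge, the conjecture has remained open even for finite $S$.

### 1.3 New results

**Theorem 1.** *Let $\mathfrak I$ be any AVQC, in any of the three modes.*

*(a) $Q_{\rm det}(\mathfrak I,\lambda)=Q_{\rm rand}(\mathfrak I,\lambda)$ for every $\lambda\in[0,1)$.*

*(b) Suppose that some random $(n_0,L_0)$ code has error less than $1-1/L_0$. Then there is a constant $c$ with the following property. For every random $(n,L)$ code with error $\varepsilon$ and every $\delta\in(0,1)$, there is a deterministic $(n',L)$ code with error at most $\varepsilon+\delta$ and $n'\le n+c\log(2n/\delta)$.*

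In particular, (1) is the unassisted quantum capacity of every AVQC. Since $Q_{\rm rand}$ is continuous in $\mathfrak I$, so is $Q_{\rm det}$. This was left open in [5].

A channel $\mathcal N$ is *entanglement annihilating* (EA) if $\mathcal N^{\otimes k}(\rho)$ is fully separable for every $k$ and every state $\rho$. Such channels are called $\infty$-locally entanglement annihilating in [10, 11]. Theorem 1 rests on the following criterion.

**Theorem 2.** *If the closed convex hull of $\mathfrak I$ contains no EA channel, then $C_{\rm det}(\mathfrak I)>0$. More precisely, there is a constant $c$ such that, for all $K\ge1$ and $\delta\in(0,1)$, a deterministic code without state information sends one of $K$ messages in at most $c\log(2K/\delta)$ uses, with error at most $\delta$ for every message and state sequence.*

Now let $\mathcal N:A\otimes J\to B$ be a channel whose second input belongs to the jammer, who may choose an entangled state $\sigma$ on $J^n$. Let $Q(\mathcal N)$ be the random-code quantum capacity against all such $\sigma$. By [6], it equals (1) for the family $\{\mathcal N(\cdot\otimes\sigma):\sigma\text{ a state on }J\}$.

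A bipartite state has *Schmidt number* at most $r$ if it is a mixture of pure states of Schmidt rank at most $r$. Local channels preserve this property [17]. For $\kappa\ge0$, let $Q_\kappa(\mathcal N)$ be the deterministic capacity against all $\sigma$ of Schmidt number at most $2^{\kappa n}$ between the first $\lfloor n/2\rfloor$ uses and the rest. This covers every jammer with $\kappa n$ qubits of memory and unlimited classical memory.

**Theorem 3.** *(a) If $\kappa<Q(\mathcal N)/2$, then $Q_\kappa(\mathcal N)=Q(\mathcal N)$.*

*(b) For every $d\ge3$ there is a channel with $Q(\mathcal N)\ge\log d-1$ and $Q_\kappa(\mathcal N)=0$ for all $\kappa\ge\frac12\log d$.*

So the equality fails for unrestricted quantum jammers. Letting $d\to\infty$ shows that no constant larger than $1/2$ works in (a).

### 1.4 Method

For the extension to state information, we adapt the method of Pereg and Steinberg [8] for classical broadcast channels with causal state information. They apply Ahlswede's random permutations [2] to Shannon strategies [9] instead of codewords. Strategies do not depend on the state, so permuting them respects causality. They then shrink the shared randomness to a short seed [1] and send it as a prefix. The last step needs an extra hypothesis, that the channel from strategies to outputs is not symmetrizable.

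We use quantum strategies, and what we permute is an entanglement test on the strategy inputs. The new point is that the extra hypothesis then holds automatically. A classical jammer can destroy entanglement between channel uses, but cannot create it. Alice can therefore signal by switching entanglement on and off, and Bob can check all permutations without knowing which one she used.

### 1.5 Standard tools

Besides Hoeffding's inequality and the Gilbert–Varshamov bound, we use the following facts. Only (T1) is needed for Theorem 1.

- **(T1)** A state $\omega$ on $\mathbb C^L\otimes\mathbb C^L$ with $\operatorname{tr}\Phi_L\omega>1/L$ is *distillable* [12]. That is, local operations and classical communication (LOCC) turn sufficiently many copies into a state arbitrarily close to $\Phi_2$.
- **(T2)** If $0\le X_j\le I$ are independent random $D\times D$ matrices with $\sum_j\mathbb EX_j\le\mu I$, then $\Pr\{\|\sum_jX_j\|\ge x\}\le D(e\mu/x)^x$ for $x\ge\mu$ [13].
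- **(T3)** If $P$ is a Haar-random projector of rank $pD$ on $\mathbb C^D$ and $\|\phi\|\le1$, then $\Pr\{\langle\phi|P|\phi\rangle>p+t\}\le2e^{-c_0Dt^2}$ for $t>0$, with $c_0>0$ universal. This is Lévy's lemma; see [16].
- **(T4)** For projectors $Q_1,\dots,Q_k$ and a state $\omega$, we have $1-\operatorname{tr}(Q_k\cdots Q_1\omega Q_1\cdots Q_k)\le4\sum_i\operatorname{tr}(I-Q_i)\omega$ [14].
- **(T5)** If $0\le G\le I$ and a state $\omega$ has $\operatorname{tr}G\omega\ge1-y$, then $\|\omega-\sqrt G\,\omega\sqrt G\|_1\le2\sqrt y$. This is the gentle measurement lemma of Winter and Ogawa–Nagaoka; see [15, §9.4].

## 2. Signalling with entanglement: proof of Theorem 2

Let $\mathcal K$ be the closed convex hull of $\mathfrak I$. It is compact, and we assume that it contains no EA channel. Call a Hermitian operator $W$ on $B^k$ a *witness* if $\operatorname{tr}W(\beta_1\otimes\dots\otimes\beta_k)\ge0$ for all states $\beta_i$. Positive operators count as witnesses.

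### Step 1. One test for all i.i.d. channels

**Lemma 4.** *There are $k\ge1$, $\eta>0$, a state $\rho$ on $A^k$ and a witness $W$ with $\|W\|\le1$ such that*
$$\operatorname{tr}W\mathcal N^{\otimes k}(\rho)\le-5\eta\qquad\text{for all }\mathcal N\in\mathcal K.$$

*Proof.* Let $\mathcal C$ be the set of functions on $\mathcal K$ of the form $\mathcal N\mapsto\operatorname{tr}W\mathcal N^{\otimes k}(\rho)$, where $k$ is arbitrary, $\rho$ is a state and $W$ is a witness.

The set $\mathcal C$ is closed under nonnegative scalar multiples. It is also closed under sums and products. For these, use the input $\rho\otimes\rho'$ with the witness $W\otimes I+I\otimes W'$ or $W\otimes W'$, respectively.

We claim that every continuous $g\ge0$ on $\mathcal K$ is a uniform limit of members of $\mathcal C$. Choose finitely many states $\rho_j$ and operators $0\le H_j\le I$ such that the numbers $x_j(\mathcal N)=\operatorname{tr}H_j\mathcal N(\rho_j)$ determine $\mathcal N$. These coordinates embed $\mathcal K$ in a unit cube, and both $x_j$ and $1-x_j$ lie in $\mathcal C$. By Tietze's theorem, $g$ extends to a nonnegative continuous function on the cube. Its Bernstein polynomials converge to it uniformly. They are nonnegative combinations of products of the $x_j$ and $1-x_j$, so they lie in $\mathcal C$. This proves the claim.

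For each $\mathcal N\in\mathcal K$, some output $\mathcal N^{\otimes k}(\rho)$ is not fully separable. A separating hyperplane gives $f\in\mathcal C$ with $f(\mathcal N)<0$. By compactness there are $f_1,\dots,f_p\in\mathcal C$ with $\min_if_i<0$ everywhere on $\mathcal K$. Put $g_i=\max(-f_i,0)$. Then
$$\sum_ig_if_i=-\sum_ig_i^2$$
is bounded above by a negative constant. Replacing each $g_i$ by a close enough member of $\mathcal C$ gives a member of $\mathcal C$ that is also bounded above by a negative constant. Rescale its witness to have norm at most 1. ∎

### Step 2. Permuting the test

Fix an integer $\ell\ge k^2/\eta$ and a state $\tau$ on $A$. Let $\Gamma$ be the set of permutations of $\{1,\dots,\ell\}$. For $\gamma\in\Gamma$, let $\rho_\gamma$ be the state with $\rho$ in positions $\gamma(1),\dots,\gamma(k)$ and $\tau$ in every other position. Let $W_\gamma$ act as $W$ on those $k$ positions and as the identity elsewhere. Define
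$$w(\gamma,s^\ell)=\operatorname{tr}W_\gamma\mathcal N_{s^\ell}(\rho_\gamma)=\operatorname{tr}W\big(\mathcal N_{s_{\gamma(1)}}\otimes\dots\otimes\mathcal N_{s_{\gamma(k)}}\big)(\rho)\in[-1,1].$$

Suppose the $k$ indices in the last expression were independent and uniform. Its mean would then be $\operatorname{tr}W\bar{\mathcal N}^{\otimes k}(\rho)\le-5\eta$, where $\bar{\mathcal N}=\frac1\ell\sum_i\mathcal N_{s_i}\in\mathcal K$. Independent indices fail to be distinct with probability at most $k^2/(2\ell)$, so conditioning on distinctness changes the mean by at most $k^2/\ell\le\eta$. Hence
$$\frac1{|\Gamma|}\sum_{\gamma}w(\gamma,s^\ell)\le-4\eta\qquad\text{for every }s^\ell.\tag{2}$$

On the other hand, $\mathcal N_{s^\ell}(\tau^{\otimes\ell})$ is a product state. Therefore
$$\operatorname{tr}W_\gamma\mathcal N_{s^\ell}(\tau^{\otimes\ell})\ge0\qquad\text{for every }s^\ell\text{ and every }\gamma.\tag{3}$$
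Because (3) holds for each $\gamma$ separately, Bob will not need to know $\gamma$.

### Step 3. Sending one bit

A *round* consists of $b$ blocks of $\ell$ uses, with $b$ chosen below. To send $0$, Alice puts $\tau$ in every position. To send $1$, she privately draws a uniform $\gamma\in\Gamma$ and sends $\rho_\gamma$ in every block of the round.

Bob privately draws independent uniform $\gamma_1,\dots,\gamma_b\in\Gamma$. He measures $W_{\gamma_t}$ on block $t$ and obtains $Y_t\in[-1,1]$. For each $\theta\in\Gamma$ he computes
$$Z_\theta=\frac1b\sum_{t=1}^b|\Gamma|\,\mathbf 1\{\gamma_t=\theta\}\,Y_t .$$
The round *fires* if $Z_\theta<-\eta$ for some $\theta$.

Fix the jammer's states $s^{(1)},\dots,s^{(b)}\in S^\ell$, and condition on Alice's choice. The summands of $Z_\theta$ are independent and lie in $[-|\Gamma|,|\Gamma|]$. The mean of the $t$-th summand is the expectation of $W_\theta$ in the output of block $t$. By Hoeffding's inequality, $Z_\theta$ deviates from its mean by at least $\eta$ in a given direction with probability at most
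$$h=\exp\!\big(-b\eta^2/(2|\Gamma|^2)\big).$$

If the bit is $0$, then (3) gives $\mathbb EZ_\theta\ge0$ for all $\theta$. The round fires with probability at most $|\Gamma|h$.

If the bit is $1$ and Alice drew $\gamma$, then $Z_\gamma$ has mean $\bar w(\gamma)=\frac1b\sum_tw(\gamma,s^{(t)})$. Let $p$ be the fraction of $\gamma$ with $\bar w(\gamma)\le-2\eta$. The average of $\bar w$ over $\Gamma$ is at least $-p-2\eta$, and by (2) it is at most $-4\eta$. So $p\ge2\eta$, and the round fires with probability at least $2\eta(1-h)$.

Now run $q=\lceil3/\eta\rceil$ rounds with fresh private randomness, and let Bob output $1$ if any round fires. Choose $b$ so that $q|\Gamma|h\le1/16$. For every state sequence, the error is at most $1/16$ on input $0$, and at most $(1-\eta)^q\le e^{-3}<1/16$ on input $1$.

Averaging over the private randomness gives two fixed input states and one fixed two-outcome measurement. This is a deterministic code of constant length $qb\ell$.

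### Step 4. Sending many bits

By the Gilbert–Varshamov bound, there is a binary code of length $\nu$ with minimum distance at least $\nu/4$ and at least $2^{\nu/6}$ words. Send each of its bits by Step 3.

Given the message and the state sequence, the bit errors are independent and each has probability at most $1/16$. Nearest-neighbour decoding fails only if at least $\nu/8$ bits are wrong, which has probability at most $e^{-\nu/128}$. Taking $\nu=\lceil6\log K+128\ln(1/\delta)\rceil$ proves Theorem 2. ∎

## 3. Proof of Theorem 1

We need two auxiliary lemmas. The first is Ahlswede's elimination technique [1], in a form that covers infinite $S$ and state information.

**Lemma 5.** *In each mode, for every random $(n,L)$ code with error $\varepsilon$ and every $\delta\in(0,1)$, there is a random $(n,L)$ code that is uniform on $K$ deterministic codes and has error at most $\varepsilon+\delta$. Here $\log K\le c_1\log(2n/\delta)$, and $c_1$ depends only on $|A|$ and $|B|$.*

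*Proof.* Channels lie in the diamond-norm unit ball of a real vector space of dimension $a=|A|^2|B|^2$. So there are a set $S_0\subseteq S$ with $|S_0|\le(1+4n/\delta)^a$ and a map $s\mapsto\hat s\in S_0$ with $\|\mathcal N_s-\mathcal N_{\hat s}\|_\diamond\le\delta/(2n)$. By telescoping, $\|\mathcal N_{s^n}-\mathcal N_{\hat s^n}\|_\diamond\le\delta/2$.

Sample $K$ codes independently from the random code. For a fixed sequence in $S_0^n$, their mean error exceeds $\varepsilon+\delta/2$ with probability at most $e^{-K\delta^2/2}$. Take $K=\lfloor2an\delta^{-2}\ln(1+4n/\delta)\rfloor+1$. By the union bound, some sample has mean error at most $\varepsilon+\delta/2$ on all of $S_0^n$.

If the encoder has state information, let it use $\hat s_i$ in place of $s_i$. This preserves causality. In every mode, the error at $s^n$ then exceeds the error at $\hat s^n$ by at most $\delta/2$. ∎

The second lemma uses the link between tensor powers and distillability developed by Müller-Hermes, Reeb and Wolf [11].

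**Lemma 6.** *The Choi state of an EA channel is not distillable. Consequently, if $\mathcal V$ is EA, then $F(\mathcal D\circ\mathcal V\circ\mathcal E)\le1/L$ for all channels $\mathcal E$ from $\mathbb C^L$ and $\mathcal D$ to $\mathbb C^L$.*

*Proof.* Suppose that $\Lambda$ is EA and its Choi state $\omega$ is distillable. LOCC maps have product Kraus operators. Selecting one and rescaling it, we find for each $\xi>0$ an integer $k$ and operators $X,Y$ such that
$$\omega_\xi=(X\otimes Y)\,\omega^{\otimes k}(X\otimes Y)^\dagger$$
is a two-qubit state with $\operatorname{tr}\Phi_2\omega_\xi\ge1-\xi$.

Moving $X$ across the maximally entangled state gives $\omega_\xi=(\mathrm{id}\otimes\Theta_\xi)(\Phi_2)$, where
$$\Theta_\xi(\cdot)=Y\Lambda^{\otimes k}(Z\,\cdot\,Z^\dagger)Y^\dagger$$
and $Z$ is a multiple of $X^{T}$. As $\xi\to0$ we have $\omega_\xi\to\Phi_2$, so the qubit maps $\Theta_\xi$ converge to the identity. Hence $(\Theta_\xi\otimes\Theta_\xi)(\Phi_2)\to\Phi_2$.

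But $\Lambda^{\otimes2k}$ maps positive operators to separable ones, so each $(\Theta_\xi\otimes\Theta_\xi)(\Phi_2)$ is separable. The separable cone is closed, and we have a contradiction.

For the second statement, $\mathcal D\circ\mathcal V\circ\mathcal E$ is EA whenever $\mathcal V$ is. Apply (T1) to its Choi state. ∎

**Proof of Theorem 1(b).**

*The strategy channel.* By the hypothesis and Lemma 5, there is a random $(n_0,L_0)$ code with error $\varepsilon_0<1-1/L_0$ that is uniform on $K_0$ codes. Write these codes as $(\mathcal E_{j,\mathbf s},\mathcal D_j)$, with $1\le j\le K_0$ and $\mathbf s\in S^{n_0}$. The dependence on $\mathbf s$ is whatever the mode allows.

Let $U=\mathbb C^{K_0}\otimes\mathbb C^{L_0}$. Define the quantum Shannon strategy $\Xi_{\mathbf s}:U\to A^{n_0}$ as follows: measure the first register to obtain $j$, then apply $\mathcal E_{j,\mathbf s}$ to the second. The channels
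$$\mathcal V_{\mathbf s}=\mathcal N_{\mathbf s}\circ\Xi_{\mathbf s},\qquad\mathbf s\in S^{n_0},$$
form an AVQC $\mathfrak V$ from $U$ to $B^{n_0}$.

Any code for $\mathfrak V$ without state information can be run on $\mathfrak I$ in the given mode. Alice prepares all the $U$-systems in advance and applies $\Xi$ block by block. In particular, the permutations of Section 2 act on the $U$-systems and do not violate causality.

*It satisfies the hypothesis of Theorem 2.* Every $\mathcal V\in\mathfrak V$ obeys
$$\frac1{K_0}\sum_jF\big(\mathcal D_j\circ\mathcal V(|j\rangle\langle j|\otimes\cdot)\big)\ge1-\varepsilon_0>\frac1{L_0}.$$
The left side is affine and continuous in $\mathcal V$, so the bound holds on the closed convex hull of $\mathfrak V$. For each $\mathcal V$ in that hull, one of the fidelities exceeds $1/L_0$. By Lemma 6, $\mathcal V$ is not EA.

Theorem 2 now gives deterministic codes for $\mathfrak I$ that send one of $K$ messages with maximal error $\delta/2$ in $O(\log(2K/\delta))$ uses.

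*Concatenation.* Given a random $(n,L)$ code with error $\varepsilon$, apply Lemma 5 with $\delta/2$ to obtain $K$ codes. Alice privately picks one of them uniformly, sends its index as a prefix, and then uses it. Bob decodes the prefix and applies the corresponding decoder. This is a deterministic code, and the prefix has length $O(\log(2n/\delta))$.

Given the index and the state sequence, the prefix output is in a product state with everything else. The fidelity is therefore at least $(1-\delta/2)(1-\varepsilon-\delta/2)\ge1-\varepsilon-\delta$. ∎

**Proof of Theorem 1(a).** Clearly $Q_{\rm det}\le Q_{\rm rand}$. Suppose random $(n,L_n)$ codes achieve a positive rate at error level $\lambda<1$. Then $L_n\to\infty$, so the hypothesis of (b) holds.

For large $N$, apply (b) with $n=N-\lceil c\log(2N^2)\rceil$ and $\delta=1/N$, and pad the result to length $N$. These deterministic codes achieve the same rate at the same error level. ∎

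**Remark.** Theorem 2 also applies to many channels of zero quantum capacity. Every entangled two-qubit state is distillable [18]. By Lemma 6, an AVQC with qubit input and output therefore has $C_{\rm det}>0$ whenever its closed convex hull contains no entanglement-breaking channel.

## 4. Quantum jammers: proof of Theorem 3(a)

A jammer with linear quantum memory may be able to imitate any short prefix. We therefore encode the seed in the data block itself. Seed $j$ confines the data to a random subspace of relative dimension about $T^{-j}$. The jammer has too little entanglement to push the state into one of the smaller subspaces, so Bob can recover $j$ as the largest index whose subspace test succeeds.

Product states are allowed for every $\kappa$, so (1) gives $Q_\kappa(\mathcal N)\le Q(\mathcal N)$. For the other direction, fix $R$ with $2\kappa<R<Q(\mathcal N)$.

We construct codes of length $2m$ that work against Schmidt number at most $r=\lfloor2^{\kappa(2m+1)}\rfloor$ between the two halves. This also handles length $2m+1$, by ignoring the last use.

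### Step 1. Parameters and random choices

For all large $m$ there is a random $(m,L)$ code with $L\ge2^{mR}$ and error at most $\varepsilon=\varepsilon_m\to0$ against all states on $J^m$. We may assume $\varepsilon\ge1/m$. Put
$$u=\log\frac1\varepsilon,\quad\delta=\frac1{\sqrt u},\quad K=\Big\lceil\frac{4m\log|J|+4}{\sqrt u}\Big\rceil,\quad T=\lceil u\rceil,\quad M=\Big\lfloor\frac{L^2}{T^K}\Big\rfloor .$$
Then $\delta\to0$, $T\to\infty$ and $K\log T=o(m)$. Hence $\log M\ge2mR-o(m)$.

Independently for $j=1,\dots,K$, draw a pair $(\mathcal E_j,\mathcal D_j)$ from the random code and an independent Haar-random isometry
$$V_j:\mathbb C^M\otimes\mathbb C^{T^{K-j}}\to\mathbb C^L\otimes\mathbb C^L .$$
The projector $P_j=V_jV_j^\dagger$ has rank $p_jL^2$, where $p_j=MT^{K-j}/L^2$. Thus $p_i/p_j=T^{j-i}$, and $p_j\ge T^{-K}/2=2^{-o(m)}$.

For a state $\sigma$ on $J^{2m}$, define
$$\Lambda_{j,\sigma}=(\mathcal D_j\otimes\mathcal D_j)\circ\mathcal N^{\otimes2m}(\cdot\otimes\sigma)\circ(\mathcal E_j\otimes\mathcal E_j),\qquad x_j(\sigma)=1-F_e\Big(\frac{P_j}{p_jL^2},\Lambda_{j,\sigma}\Big).$$
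Here $F_e(\rho,\Lambda)=\langle\psi|(\mathrm{id}\otimes\Lambda)(|\psi\rangle\langle\psi|)|\psi\rangle$ for any purification $\psi$ of $\rho$. In terms of Kraus operators $A_a$ of $\Lambda$ it equals $\sum_a|\operatorname{tr}\rho A_a|^2$, so it is convex in $\rho$.

### Step 2. A good choice exists

We show that, for large $m$, the following hold together with positive probability.

- **(i)** $\frac1K\sum_jx_j(\sigma)\le\delta$ for every state $\sigma$ on $J^{2m}$.
- **(ii)** $\operatorname{tr}P_j\zeta\le2p_j$ for every $j$ and every state $\zeta$ on $\mathbb C^L\otimes\mathbb C^L$ of Schmidt number at most $r$.

*Property (i).* As in [6], we treat the error as an observable of the jammer's system. Since $x_j$ is affine with values in $[0,1]$, we have $x_j(\sigma)=\operatorname{tr}X_j\sigma$ with $0\le X_j\le I$.

The mean of $P_j/(p_jL^2)$ is $\pi_L\otimes\pi_L$, so convexity of $F_e$ gives
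$$\mathbb E\,x_j(\sigma)\le\mathbb E\,[1-F(\Lambda_{j,\sigma})]\le2\varepsilon .$$
The last step uses $I-\Phi_L\otimes\Phi_L\le(I-\Phi_L)\otimes I+I\otimes(I-\Phi_L)$. Each of the two terms gives the error of the original random code against a marginal of $\sigma$.

Thus $\mathbb EX_j\le2\varepsilon I$. For large $m$ we have $2e\varepsilon/\delta\le2^{-u/2}$. By (T2), property (i) fails with probability at most
$$|J|^{2m}(2e\varepsilon/\delta)^{\delta K}\le|J|^{2m}\,2^{-K\sqrt u/2}\le\tfrac14 .$$

*Property (ii).* We use a net argument in the style of [16]. It suffices to treat unit vectors of Schmidt rank at most $r$. Viewed as an $L\times L$ matrix, such a vector is a product $YZ$, where $Y$ is $L\times r$ with operator norm at most 1, and $Z$ is $r\times L$ with Hilbert–Schmidt norm at most 1.

Take $(p_j/8)$-nets of these two unit balls. Their products form a set of at most $(24/p_j)^{4rL}$ vectors of norm at most 1, and each vector under consideration is within $p_j/4$ of one of them. This approximation changes the expectation of $P_j$ by at most $p_j/2$. By (T3) with $t=p_j/2$, property (ii) fails with probability at most
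$$\sum_{j=1}^K2\exp\!\Big(4rL\ln\frac{24}{p_j}-\frac{c_0}4\,p_j^2L^2\Big).$$
This tends to $0$, because $r/L\le2^{\kappa-(R-2\kappa)m}$, $p_j\ge2^{-o(m)}$ and $L\ge2^{mR}$.

Fix a choice that satisfies (i) and (ii).

### Step 3. The encoder

Alice privately draws a uniform $j\in\{1,\dots,K\}$. She appends a maximally mixed state of dimension $T^{K-j}$ to her $M$-dimensional input. She then applies $V_j$, followed by $\mathcal E_j\otimes\mathcal E_j$.

Fix a jammer state $\sigma$ of Schmidt number at most $r$, and write $x_j=x_j(\sigma)$. Let the input be half of $\Phi_M$, and let $\omega_j$ be Bob's state given $j$.

If Bob knew $j$, he could use the following decoder $\mathcal R_j$. He applies $\mathcal D_j\otimes\mathcal D_j$ and measures $\{P_j,I-P_j\}$. On the first outcome he inverts $V_j$ and discards the appended system. On the second he outputs a fixed state.

Purifying the appended system turns the state after $V_j$ into a purification of $P_j/(p_jL^2)$. By monotonicity of fidelity, $\mathcal R_j$ therefore achieves fidelity at least $1-x_j$.

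### Step 4. Bob finds the seed

Let $\Pi_i=(\mathcal D_i\otimes\mathcal D_i)^*(P_i)$, so that $0\le\Pi_i\le I$. A purification of $P_j/(p_jL^2)$ lies in the range of $I\otimes P_j$. Hence
$$\operatorname{tr}\Pi_j\omega_j\ge1-x_j .\tag{4}$$

Next, $P_j/(p_jL^2)\le p_j^{-1}\,\pi_L\otimes\pi_L$. This gives $\operatorname{tr}\Pi_i\omega_j\le p_j^{-1}\operatorname{tr}P_i\zeta$, where
$$\zeta=(\mathcal D_i\otimes\mathcal D_i)\,\mathcal N^{\otimes2m}\big(\mathcal E_j(\pi_L)\otimes\mathcal E_j(\pi_L)\otimes\sigma\big).$$
The state $\zeta$ arises from $\sigma$ by local channels on the two halves, so its Schmidt number is at most $r$. By (ii),
$$\operatorname{tr}\Pi_i\omega_j\le2p_i/p_j=2T^{j-i}.\tag{5}$$

Realize each test $\{\Pi_i,I-\Pi_i\}$ as a projective measurement, using its own ancilla. Perform the tests in the order $i=K,K-1,\dots,1$, and output the first index that passes, or $1$ if none does. This procedure defines a POVM $\{G_i\}$ on $B^{2m}$ that does not depend on $\sigma$. By (T4), (4) and (5),
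$$1-\operatorname{tr}G_j\omega_j\le4\Big(x_j+\sum_{i>j}2T^{j-i}\Big)\le4x_j+\frac8{T-1}=:y_j .$$

Bob's decoder is $\omega\mapsto\sum_i\mathcal R_i(\sqrt{G_i}\,\omega\sqrt{G_i})$. Given $j$, keep only the term $i=j$ and apply (T5) to the joint state of Bob and the reference system. The fidelity is at least $1-x_j-2\sqrt{y_j}$.

Average over $j$, using (i) and the concavity of the square root. The error is at most
$$\delta+2\sqrt{4\delta+8/(T-1)},$$
which tends to $0$ uniformly in the allowed $\sigma$. The rate is $\frac1{2m}\log M\ge R-o(1)$. Letting $R\uparrow Q(\mathcal N)$ proves Theorem 3(a). ∎

## 5. Sharpness

Let $\mathbb F$ be the swap on $\mathbb C^d\otimes\mathbb C^d$, and let $\mathcal S(X)=\frac12(X+\mathbb FX\mathbb F)$. For every channel $\Lambda$ on $\mathbb C^d$ and every state $\sigma$,
$$I_c\big(\pi_d,\mathcal S(\Lambda(\cdot)\otimes\sigma)\big)\ge I_c(\pi_d,\Lambda)-1 .\tag{6}$$
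Indeed, if Bob also received the classical bit $C$ recording whether the swap occurred, the coherent information would be $I_c(\pi_d,\Lambda)$. Discarding $C$ lowers it by $H(C|B)-H(C|A'B)\le1$, where $A'$ is the reference system.

We also use Ericson's symmetrization argument [19]. If distributions $P(\cdot|i,j)$ on $\{1,\dots,L\}$ are symmetric in $i,j$, then $P(i|i,j)+P(j|j,i)\le1$ for $i\ne j$. Hence, for $L\ge2$,
$$\frac1{L^2}\sum_{i,j}P(i|i,j)\le\frac12+\frac1{2L}\le\frac34 .\tag{7}$$

**Proof of Theorem 3(b).** Take $A=J=\mathbb C^d$ and $\mathcal N=\mathcal S$. Formula (1) with maximally mixed inputs, together with (6), gives $Q(\mathcal N)\ge\log d-1$.

If $\kappa\ge\frac12\log d$, every state on $J^n$ is allowed. Given a deterministic code with $L\ge2$, put $\rho_i=\mathcal E(|i\rangle\langle i|)$ and
$$P(k|i,j)=\langle k|\,\mathcal D\big(\mathcal S^{\otimes n}(\rho_i\otimes\rho_j)\big)|k\rangle .$$
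This is symmetric in $i,j$. Since $\Phi_L\le\sum_i|ii\rangle\langle ii|$, the fidelity against the jammer state $\rho_j$ is at most $\frac1L\sum_iP(i|i,j)$. By (7), it is at most $3/4$ for some $j$. Thus $Q_\kappa(\mathcal N)=0$. ∎

The same example shows that the entanglement in the prefix of Section 3 cannot be avoided.

**Proposition 7.** *There is a finite, 1-symmetrizable AVQC with $Q_{\rm det}>0$ on which every deterministic classical code with at least two messages and fully separable codewords has average error at least $1/4$.*

*Proof.* Take $d=3$ and $\Lambda(\rho)=(1-p)\rho+p\pi_3$, with $p>0$ so small that $I_c(\pi_3,\Lambda)>1$. The outputs of $\Lambda$ form a compact subset of the relative interior of the state space. They therefore lie in the convex hull of finitely many states $\sigma_s$.

Put $\mathcal N_s(\rho)=\mathcal S(\Lambda(\rho)\otimes\sigma_s)$. By (1), (6) and Theorem 1, $Q_{\rm det}>0$.

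If $\rho_j$ is fully separable, then $\Lambda^{\otimes n}(\rho_j)=\sum_{s^n}q_j(s^n)\,\sigma_{s_1}\otimes\dots\otimes\sigma_{s_n}$ for some distribution $q_j$. For fully separable codewords, it follows that
$$\sum_{s^n}q_j(s^n)\,\mathcal N_{s^n}(\rho_i)=\mathcal S^{\otimes n}\big(\Lambda^{\otimes n}(\rho_i)\otimes\Lambda^{\otimes n}(\rho_j)\big)$$
is symmetric in $i,j$. For $n=1$ this is 1-symmetrizability. For every $n$, (7) gives the error bound. ∎
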